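# Subspace Augmentation for Syndrome Decoding: High-Rate Reed–Muller Codes Achieve Capacity on the Binary Symmetric Channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Reed–Muller code RM$(m,m-r-1)$ has length $N=2^m$ and $K=\sum_{i\le r}\binom mi$ parity checks. When its rate tends to one, Shannon's bound allows it to correct about $K/\log_2(N/K)$ random errors. Abbe, Shpilka and Wigderson asked whether this bound is attained. For $r=\gamma m$ with $0<\gamma<1/2$, the known guarantees fall short of it by a power of $N$. We prove that the bound is attained, with the sharp constant and vanishing block error probability, whenever $r=\Omega(m)$. The proof uses an augmentation step resembling that of compressive MUSIC. Taking the quotient by the atoms of a random flat shows that almost all errors can be located. Taking the quotient by the span of a partial support estimate then removes the remaining ambiguity.

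## I. Introduction

Syndrome decoding is sparse recovery over $\mathbb F_2$. For $x\in\mathbb F_2^m$, let the *atom* $v(x)\in\mathbb F_2^K$ list the values at $x$ of all multilinear monomials of degree at most $r$. These atoms are the columns of a parity-check matrix of RM$(m,m-r-1)$. An error set $e\subseteq\mathbb F_2^m$ has syndrome $S(e)=\sum_{x\in e}v(x)$, and maximum likelihood decoding is the problem

$$\text{minimize } |e'|\quad\text{subject to } S(e')=S(e). \tag{I.1}$$

On the binary symmetric channel (BSC), each point lies in $e$ independently with probability $p<1/2$. There are only $2^K$ syndromes, so reliable recovery requires

$$Nh_2(p)\le(1+o(1))K, \tag{I.2}$$

where $h_2$ is the binary entropy in bits.

Condition (I.2) is known to be asymptotically sufficient at constant rate [4]–[6]. When $K/N\to0$, it must be matched to within a *multiplicative* factor $1+o(1)$, which the constant-rate theorems do not provide. This high-rate problem was formulated by Abbe, Shpilka and Wigderson [2] and studied further in [3], [8]. For $r=\gamma m$, the approach of those papers reaches at most $N^{h_2(\gamma/2)+o(1)}$ errors, while (I.2) allows $N^{h_2(\gamma)+o(1)}$.

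This paper settles the problem for all $r=\Omega(m)$. The proof has a parallel in the compressive MUSIC algorithm of Kim, Lee and Ye [1]. They estimate part of a support probabilistically, adjoin the corresponding atoms to a known subspace, and test the remaining atoms modulo the enlarged subspace. The analogous operation is very cheap for Reed–Muller atoms, because a flat with far more than $K$ points can span only $o(K)$ dimensions. We use it first to probe the likelihood of the syndrome, and then to complete a partial support.

Section II formulates the problem. Section III reviews existing approaches and states the main theorem. Section IV develops the augmentation criterion, and Section V derives exact recovery from it. Sections VI and VII contain the discussion and conclusion. The longer proofs are in the appendices.

## II. Problem Formulation and Mathematical Preliminaries

Put $K(n,a)=\sum_{i\le a}\binom ni$ and $R(n,a)=2^{-n}K(n,a)$. Entropy $H$, mutual information $I$ and divergence $D$ are in nats. A *flat* is an affine subspace. Subsets are added modulo two.

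**Definition 2.1 (Large system model).** Fix $\gamma_0>0$ and $0<\varepsilon<1/2$. Let $m\to\infty$ with
$$r/m\to\gamma\in[\gamma_0,1/2],\qquad K/N\to0,\qquad Nh_2(p)=(1-\varepsilon)K .$$

Set $L=\ln\frac{1-p}p$. Then $L\to\infty$, $L=O(m)$ and $pN=\Theta(K/L)$. The letters $c,C$ denote positive constants independent of $m$, and $m$ is always large. We write $\mathsf{negl}$ for a quantity bounded by $e^{-\Omega(m^2)}$. Such a quantity absorbs factors $2^{O(m)}$.

If $\gamma<1/2$, then $L=\Theta(m)$. In that case, for $n=m-o(m)$ and $a=r-o(m)$, we have $K(n,a)=\Theta(\binom na)$. Hence, for $0\le u,u'=o(m)$,

$$R(n-u,a-u')=R(n,a)\,2^u\gamma^{u'}(1-\gamma)^{u-u'}\,2^{o(u+u')+O(1)}. \tag{II.1}$$

**Definition 2.2 (System).** A *system* is a set $\Omega\subseteq\mathbb F_2^n$ with atoms $v_y$, $y\in\Omega$, in a finite $\mathbb F_2$-space. The random set $e\subseteq\Omega$ contains each point independently with probability $p$. The observation is $S=\sum_{y\in e}v_y$, with law $P$. The *cube* $(n,a)$ is the system of degree-$a$ atoms on $\mathbb F_2^n$, and its observation is written $S_a(e)$.

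**Definition 2.3 (Augmentation).** To *augment* a system by a set $B$ is to reduce all atoms modulo $G_B=\operatorname{span}\{v_y:y\in B\cap\Omega\}$ and to replace $\Omega$ by $\Omega\setminus B$. Quantities of the augmented system carry a superscript $B$. A *$J$-probe* is a set $F=\{x:Mx=b\}$, with $M\in\mathbb F_2^{J\times n}$ and $b\in\mathbb F_2^J$ uniform.

The syndrome $S_a(e)$ records $\sum_{x\in e}g(x)$ for every polynomial $g$ of degree at most $a$. Augmentation by $B$ retains exactly those $g$ that vanish on $B$. For a $J$-probe, the events $\{x\in F\}$ are pairwise independent and have probability $2^{-J}$.

Let $P_y$ be the law of $S(e\setminus y)$, and let $\mu_y=\mathbb E[e_y\mid S]$. Define

$$\ell_y(s)=\ln\frac{P(s)}{P(s+v_y)}\in[-L,L],\qquad \rho_y=\frac{P_y(S(e\setminus y)+v_y)}{P_y(S(e\setminus y))}.$$

We abbreviate $\ell_y=\ell_y(S)$, and note that $\ell_y^B=0$ for $y\in B$. We measure ambiguity by

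$$w=\sum_y\mathbb E(e_y-\mu_y)^2=p\sum_y\mathbb E\frac{\rho_ye^L}{1+\rho_ye^L},\qquad \sigma_A=p\sum_y\Pr[\rho_ye^L>e^A].$$

Thus $\sigma_A$ is the expected number of errors whose posterior odds are below $e^{-A}$.

We generate $e$ by flipping each position at rate one for a time $\tau$, so that $p=(1-e^{-2\tau})/2$. Let $\varphi(s)=s-1+e^{-s}\ge c\min(s^2,|s|)$.

**Lemma 2.1.** In every system the following hold.

(a) $\ell_y(s+v_y)=-\ell_y(s)$, and $\mathbb E[f(S)e^{-\ell_y}]=\mathbb Ef(S+v_y)$ for every $f$.

(b) $\frac{d}{d\tau}H(S)=\sum_y\mathbb E\ell_y$. If two laws $Q,Q'$ with the same support evolve under the noise and $g=\ln(Q/Q')$, then
$$-\tfrac d{d\tau}D(Q\|Q')=\sum_y\mathbb E_Q\,\varphi\big(g(S)-g(S+v_y)\big).$$

(c) $\mathbb E\ell_y-\mathbb E\ell_y^B=\mathbb E\varphi(\ell_y-\ell^B_y)$.

(d) Every list $\Lambda\subseteq\Omega$ computed from $S$, possibly with extra randomness, satisfies
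$$w\le\mathbb E|e+\Lambda|,\qquad \sigma_A\le\mathbb E|e\setminus\Lambda|+e^{-A}\,\mathbb E|\Lambda\setminus e|.$$

*Proof.* Part (a) is a change of variable. Part (b) follows by differentiation, using $\dot P(s)=\sum_y(P(s+v_y)-P(s))$. Part (a) gives $\mathbb Ee^{\ell_y^B-\ell_y}=\mathbb Ee^{-\ell_y^B}=1$, which proves (c).

The first bound in (d) holds because the posterior mean minimizes quadratic loss. For the second, a change of measure gives
$$\Pr[y\in\Lambda,\ \rho_y>e^{A-L}\mid y\in e]\le e^{L-A}\Pr[y\in\Lambda\mid y\notin e].$$
Multiply by $p$, sum over $y$, and use $pe^L=1-p$. ∎

A bit of mean $u$ has entropy at most $(m^2+1)u+\mathsf{negl}$. Therefore, for $n\le m$ and any random set $E\subseteq\mathbb F_2^n$,

$$H(e\mid S)\le Cm^2w+\mathsf{negl},\qquad H(E)\le Cm^2\,\mathbb E|E|+\mathsf{negl}. \tag{II.2}$$

We also use three standard inequalities. Write $\Delta_yf=f(e\cup y)-f(e\setminus y)$.

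- *Efron–Stein:* $\operatorname{Var}f\le p\sum_y\mathbb E(\Delta_yf)^2$.
- *Freedman* [12]: if $|\Delta_yf|\le b$ for all $y$, then $\Pr[f-\mathbb Ef\ge u]\le\exp\big(-u^2/(2b^2p|\Omega|+2bu)\big)$.
- *Finner* [13]: if $f_i\ge0$ are functions of independent variables, and each variable occurs in at most $\nu$ of them, then $\mathbb E\prod_if_i^{1/\nu}\le\prod_i(\mathbb Ef_i)^{1/\nu}$.

## III. Existing Approaches

### A. Reduction to erasures [2], [3], [8], [9]

An error set is determined by its degree-$r$ syndrome if its atoms of degree $\lfloor(r-1)/2\rfloor$ are linearly independent [2]. It can then be found efficiently [8]. Bhandari, Harsha, Saptharishi and Srinivasan [3] proved this independence for $(1-\varepsilon)K(m,\lfloor(r-1)/2\rfloor)$ random points, provided $r/m$ is below a small constant. The loss of half the degree is inherent in the criterion.

A different reduction [9] converts resilience to erasures of probability $q$ into resilience to errors of probability of order $q^2$. For fixed $\gamma<1/2$, this also loses a power of $N$.

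### B. Weight enumerators [2], [7]

Bounds on the weight distribution prove that low-rate codes of sufficiently small relative degree achieve BSC capacity. They do not yield the high-rate statement.

### C. Symmetry and nesting [4]–[6], [10], [11]

At constant rate, capacity was proved for erasures by Kudekar et al. [4]. For symmetric channels it was proved for bit error by Reeves and Pfister [5], and for block error by Abbe and Sandon [6]. See also [10], [11].

The nesting arguments compare Reed–Muller codes with neighbouring parameters, which have almost the same rate. For fixed $\gamma<1/2$, (II.1) shows that each such comparison changes $K/N$ by a constant factor. This is too much for (I.2).

### D. Main contribution

**Theorem 3.1.** Fix $\gamma_0,\varepsilon>0$. Suppose that $r\ge\gamma_0m$, $K/N\to0$ and $Nh_2(p)\le(1-\varepsilon)K$. Then $e$ is the unique solution of (I.1) with probability $1-o(1)$. If $r/m\to\gamma<1/2$, the failure probability is $\exp(-\Omega(m^{4/3}))$.

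## IV. An Augmentation Criterion for Locating Errors

A value of $\ell_x$ near $L$ means that an additional error at $x$ would be recognized. A value near $0$ means that it would be invisible. Augmentation by $F$ makes the points of $F$ exactly invisible, yet a probe changes the entropy very little. The first theorem shows that these two facts leave no room for intermediate behaviour.

**Theorem 4.1.** Suppose that $r\ge\gamma_0m$, $K/N\to0$ and $K/4\le Nh_2(p)\le(1-\varepsilon)K$. Let $B$ be empty, or a union of flats whose defining linear forms are jointly independent. Assume $|B|\le N/2$ and $\dim G_B=o(K)$, and consider the cube $(m,r)$ augmented by $B$.

For every integer $1\le J\le L/20$, there is a time $\tau'\in[\tau,(1+\varepsilon/4)\tau]$ at which
$$\Pr[\ell_x\le L(\tau')-2J]\le L^C2^{-cJ}\qquad(x\notin B). \tag{IV.1}$$
Moreover, at time $\tau$ we have $\sigma_{3J}\le pN\,L^C2^{-cJ}$.

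*Proof.* See Appendix A. ∎

This still permits $e^{O(J)}$ candidates for each error. To separate them, we use the fact that the likelihood of the augmented syndrome nearly reveals the number of errors outside $F$. Two plausible error sets must therefore have almost equal counts outside a random flat.

**Theorem 4.2.** For every system, every $A\ge1$ and a $J$-probe $F$ with $J\ge1$,
$$w\le C\,2^J\,\mathbb E_F\big[(A/L)^2w^F+\sigma_A^F\big].$$

*Proof.* See Appendix B. ∎

For a flat $B$ of codimension $k$ in the cube $(m,r)$, define
$$\Psi_k=H(e\setminus B\mid S\bmod G_B).$$
By affine invariance, this does not depend on the choice of $B$. A flat of codimension $k+1$ is the intersection of two flats of codimension $k\ge1$, and so is the empty set. Subadditivity of entropy therefore gives

$$\Psi_{k+1}\le2\Psi_k,\qquad H(e\mid S)\le2\Psi_k. \tag{IV.2}$$

**Corollary 4.3.** In the large system model with $\gamma<1/2$, let $k_0=\lceil\ln^2m\rceil$. Then $\Psi_{k_0}\le K2^{-c\ln^3m}$.

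*Proof.* See Appendix B. ∎

## V. Sufficient Conditions for Exact Recovery

### A. Lightly loaded cubes

Let $Z(n,a)=\mathbb E\sqrt{\rho_x}$ in the cube $(n,a)$. This is the Bhattacharyya coefficient for testing whether $x\in e$. It is nondecreasing in the noise, and $e$ can be recovered with failure probability at most $2^nZ(n,a)$. Data processing gives $Z(n,a)\le\mathbb Ee^{-\ell_x/2}$.

**Lemma 5.1.**

(a) At any noise level, $Z(n,a)\le Z(n-1,a-1)^2$ for $1\le a<n$.

(b) Let $\gamma<1/2$, $n=m-o(m)\le m$ and $a=r-o(m)$. There is a constant $C$ such that $Z(n,a)=\mathsf{negl}$ at every noise level $q$ with $p\le q\le m^{-C}R(n,a)$.

*Proof.* See Appendix C. ∎

In Sections V-B and V-C we assume $\gamma<1/2$ and $k_0\le k\le m^{2/3}$. Put $\beta=\frac12\log_2(2(1-\gamma))>0$. Call the cube $(m-k-i,\,r-i')$ *$k$-light* if $0\le i,i'\le k/\sqrt{\ln m}$. By (II.1) and $p\le R(m,r)$, every $k$-light cube satisfies

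$$R(n,a)\ge2^{\beta k}p. \tag{V.1}$$

### B. Partial support recovery under interference

The errors in a flat of codimension $k$ form a light cube, and the unresolved errors outside the flat act as interference. We say that $W$ is *$h$-confined* by $O$ if, with probability $1-\mathsf{negl}$, it lies in a set of size at most $e^h$ determined by $O$.

**Theorem 5.2.** For every $C_1$ there is $C_2$ with the following property. Let $e$ be the error set of a $k$-light cube $(n,a)$. Let $(W,O)$ be independent of $e$, with $W$ being $K2^{-C_2k}$-confined by $O$. Suppose that we observe $O$ and $Y=S_a(e)+\xi(W,O)$, for some function $\xi$. Put $\mathcal I=I(W;Y\mid O)$. Then there is a list $\Lambda=\Lambda(Y,O)$ with
$$\mathbb E|e\setminus\Lambda|\le2^{-C_1k}\mathcal I+\mathsf{negl},\qquad \mathbb E|\Lambda\setminus e|\le2^{C_2k}\mathcal I+\mathsf{negl}.$$

*Proof.* See Appendix D. ∎

- The list misses very few errors, but it may contain many false entries. These cannot be avoided in general, since $\xi$ may itself be the syndrome of a sparse set.
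- The false entries become harmless once we augment by the span of the list, because the interference is then a known subspace.

### C. Completing the support

**Theorem 5.3.** For every $C_1$ there is $C_2$ with the following property. In the cube $(m-k-2,\,r-1)$, every subspace $U$ of dimension $u\le K2^{-C_2k}$ satisfies
$$H(e\mid S_{r-1}(e)\bmod U)\le2^{-C_1k}u+\mathsf{negl}.$$

*Proof.* See Appendix E. ∎

Combining the two stages gives a contraction.

**Theorem 5.4.** There is a constant $C_*$ such that $\Psi_k\le K2^{-C_*k}$ implies
$$\Psi_{k+2}\le2^{-k}\Psi_k+\mathsf{negl}.$$

*Proof.* See Appendix E. ∎

### D. Proof of Theorem 3.1

If a set is the unique lightest one with its syndrome, then so is each of its subsets. Failure is therefore monotone in $p$. After decreasing $\varepsilon$, increasing $p$ and passing to subsequences, we may work in the large system model.

*Case $\gamma<1/2$.* Corollary 4.3 gives $\Psi_{k_0}\le K2^{-C_*k_0}$. Apply Theorem 5.4 for $k=k_0,k_0+2,\dots$ up to $m^{2/3}$. Its hypothesis persists because $k\ge2C_*+1$. The successive values of $k$ sum to $\Omega(m^{4/3})$, so (IV.2) yields
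$$H(e\mid S)\le\exp(-\Omega(m^{4/3})).$$
If $e$ is not the unique solution of (I.1), its posterior probability is at most $1/2$. This event has probability at most $H(e\mid S)/\ln2$.

*Case $\gamma=1/2$.* Here $L=o(m)$, and Hoeffding's bound gives $1/2-r/m=O(\sqrt{L/m})$. Let $s=\lceil\log_2(C'm/L)\rceil$, where $C'$ is a large constant. For $a\le n/2$ we have
$$R(n,a)-R(n-1,a-1)=2^{-n}\tbinom{n-1}a,\qquad \tbinom na=O\big(\tfrac12-\tfrac an+n^{-1/2}\big)K(n,a).$$
Hence
$$\frac{R(m-s,r-s)}{R(m,r)}=1-O\big(s\sqrt{L/m}\big)=1-o(1).$$
Apply Theorem 4.1 to the cube $(m-s,r-s)$, with $\varepsilon/2$, $B=\emptyset$ and $J=\lfloor L/20\rfloor$. Cauchy–Schwarz and $\mathbb Ee^{-\ell_x}=1$ give
$$Z(m-s,r-s)\le e^{-(L(\tau')-2J)/2}+(L^C2^{-cJ})^{1/2}\le e^{-c'L}.$$
By Lemma 5.1(a), $Z(m,r)\le e^{-c'2^sL}\le N^{-2}$. Thus some decoder succeeds with probability $1-o(1)$. The posterior probability of $e$ then exceeds $1/2$ with probability $1-o(1)$, as required. ∎

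## VI. Discussion

### A. Comparison with compressive MUSIC [1]

Two ideas have counterparts in [1]. One is to test atoms modulo an augmented span. The other is to split recovery into a partial support estimate and a completion step. The rank test of [1] needs several snapshots, whereas a decoder has only one syndrome. Here the log-likelihood increment $\ell_y^F$ plays the role of the MUSIC residual. No theorem of [1] is invoked.

### B. Relation with earlier techniques

Lemma A.1 is an area-theorem argument of the kind used in [4], [5]. Lemma 5.1(a) is a form of the boosting by restrictions in [6], [10], derived here from Finner's inequality. The small rank of flats underlies Wei's theorem on generalized Hamming weights [14]. Step 3 of Appendix A uses a variant of Talagrand's isoperimetric inequality [15], proved by Ledoux's semigroup method [16].

### C. Scope

Theorem 3.1 concerns maximum likelihood decoding and does not give an efficient decoder. It also does not cover $r=o(m)$. In that range a flat of codimension $J$ has relative rank about $e^{-Jr/m}$, so the probes in Corollary 4.3 can become too expensive.

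## VII. Conclusions and Future Work

Reed–Muller codes with rate tending to one and codegree $\Omega(m)$ achieve capacity on the BSC under block error. The proof augments the syndrome first by random flats and then by the span of a partial support. It remains to reach this threshold with a polynomial-time decoder, and to extend the method to sublinear codegree.

## Appendix A: Proof of Theorem 4.1

Call a system *transitive* if the linear automorphisms that permute its atoms act transitively on $\Omega$.

**Lemma A.1.** Suppose that a transitive system has atoms spanning $K'$ dimensions, and that $H(S)\le(1-\eta)K'\ln2$. Then $\mathbb E\ell_x\ge\eta\ln2/\ln(2/\eta)$.

*Proof.* Average over the images of a basis of atoms under the symmetry group. This shows that a subspace of codimension $d$ omits at least a fraction $d/K'$ of the atoms.

Flipping at rate one is the same as replacing a bit by a uniform bit at rate two. During an additional time $\tau_1$, the replaced positions therefore span a space of expected codimension at most $K'e^{-2\tau_1|\Omega|/K'}$. Choose $\tau_1|\Omega|=\frac12K'\ln(2/\eta)$. Conditioning on the replaced positions shows that the entropy at time $\tau+\tau_1$ is at least $(1-\eta/2)K'\ln2$.

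Apply Lemma 2.1(b) to $P$ and its translate by $v_x$. It shows that $\mathbb E\ell_x$ is nonincreasing in time. The increase in entropy is therefore at most $\tau_1|\Omega|\,\mathbb E\ell_x$, and the claim follows. ∎

In suitable affine coordinates, each flat in $B$ is the zero set of its own block of variables. The general linear groups of these blocks, together with translations of the other variables, make the augmented system transitive. Fix $x\in\Omega$, and let $F$ be a $J$-probe. Put $\delta=2^{-J}$ and $\chi=1_F-\delta$. Expectations below include $F$.

**Step 1: choice of time.** For $n\le m$ we have $K(n-1,r)\le(1-c)K(n,r)$, since $r\ge\gamma_0m$. The probe has codimension $J$ except with probability $2^{J-m}$. Hence $\mathbb E\dim G_F\le C2^{-cJ}K$.

Let $\Gamma=\mathbb E\varphi(\ell_x-\ell_x^F)$. By Lemma 2.1(b) and (c), $|\Omega|\Gamma$ is the time derivative of $\mathbb E_F[H(S)-H(S^F)]$. This difference lies between $0$ and $\mathbb E\dim G_F$. Also, $\mathbb E\ell_x$ decreases by at most $L$ after time $\tau$. Markov's inequality on $[\tau,(1+\varepsilon/4)\tau]$ gives a time $\tau'$ at which

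$$\Gamma\le CL2^{-cJ},\qquad p\sum_y\mathbb E\varphi\big(\ell_x(S)-\ell_x(S+v_y)\big)\le CL. \tag{A.1}$$

Until Step 4, all quantities refer to time $\tau'$. Lemma A.1 applies with $\eta=\varepsilon/2$, so $\mathbb E\ell_x\ge c$.

Call an error set *dark* if $\ell_x<1/L$, *bright* if $\ell_x>L-2J$, and *intermediate* otherwise.

**Step 2: intermediate sets are rare.** Let $\alpha$ be the indicator of $[1/L,\,L-2J]$, and put
$$z_y=\alpha(-\ell_y)e^{-\ell_y}-\alpha(\ell_y).$$
Lemma 2.1(a) gives
$$\mathbb E[f(S)z_y]=\mathbb E\big[\alpha(\ell_y)(f(S+v_y)-f(S))\big],\qquad \mathbb Ez_y^2\le2e^{L-2J}.$$
In particular $\mathbb Ez_y=0$.

Take for $f$ the function $\Phi^F=-\ln P^F(S^F)$. Its increment in direction $v_y$ is $\ell_y^F$, which vanishes on $F$. Consequently
$$\mathbb E\Big[\Phi^F\sum_y\chi(y)z_y\Big]=-\delta|\Omega|\,\mathbb E[\alpha(\ell_x)\ell_x^F].$$
Efron–Stein gives $\operatorname{Var}(\Phi^F\mid F)\le p|\Omega|L^2$. Pairwise independence gives
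$$\mathbb E\Big(\sum_y\chi(y)z_y\Big)^2\le2\delta|\Omega|e^{L-2J}.$$
Center $\Phi^F$ conditionally on $F$ and apply Cauchy–Schwarz. This yields $\mathbb E[\alpha(\ell_x)\ell_x^F]\le2L\sqrt\delta$. Since $\mathbb E|\ell_x-\ell_x^F|\le C(\sqrt\Gamma+\Gamma)$, we obtain

$$\Pr[\text{intermediate}]\le L\,\mathbb E[\alpha(\ell_x)\ell_x]\le L^C2^{-cJ}. \tag{A.2}$$

**Step 3: dark sets are rare.** Regard $f=\min(1,\max(0,\ell_x-1))$ as a function of $e$. Let $T_s$ be the operator that resamples each coordinate with probability $1-e^{-s}$, and put
$$g=\int_0^\infty(T_sf-\mathbb Ef)\,ds.$$
Since $\Delta_yT_sf=e^{-s}T_s\Delta_yf$, we have $|\Delta_yg|\le1$.

Under the product measure $T_s(e,\cdot)$, coordinate $y$ has variance at least $p(1-e^{-s})/2$ if $y\notin e$. It has variance at least $e^{-s}(1-e^{-s})/2$ if $y\in e$. Bessel's inequality and $\operatorname{Var}f\le1/4$ show that both
$$p\sum_{y\notin e}(\Delta_yT_sf)^2\quad\text{and}\quad\sum_{y\in e}(\Delta_yT_sf)^2$$
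are at most $1/(2(e^s-1))$. Integrating their square roots gives, at every $e$,

$$p\sum_{y\notin e}(\Delta_yg)^2\le5,\qquad\sum_{y\in e}(\Delta_yg)^2\le5. \tag{A.3}$$

Give the edge $(e,e\cup y)$, $y\notin e$, the *weight* $p\Pr[e]$ and the *mass* $p\Pr[e](\Delta_yg)^2$. By (A.3), the edges at a vertex $e$ have total mass at most $10\Pr[e]$.

The semigroup identity for the variance says that $\operatorname{Var}f$ is the weighted sum of $\Delta_yf\,\Delta_yg$ over all edges. By (A.1), the weighted sum of $(\Delta_yf)^2$ is at most $CL$. Hence

$$(\operatorname{Var}f)^2\le CL\cdot\operatorname{mass}\{\text{edges with }\Delta_yf\ne0\}. \tag{A.4}$$

There are three kinds of such edges.

*(i) One endpoint is intermediate.* These edges have mass at most $10\Pr[\text{intermediate}]$.

*(ii) The lower endpoint is dark and the upper one is bright.* The corresponding value of $\varphi$ in (A.1) is at least $ce^{L-2J}$. These edges have mass at most $CLe^{2J-L}$.

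*(iii) The lower endpoint is bright and the upper one is dark.* Let $\mathcal M$ be the mass of these edges. Those with direction $y\in F$ have expected mass $\delta\mathcal M$. On each of them, $\ell_x^F$ takes the same value at both endpoints.

If this value is at least $L/2$, the upper endpoint satisfies $\varphi(\ell_x-\ell_x^F)\ge ce^{L/2}$. Such edges have expected mass at most $C\Gamma e^{-L/2}$.

Otherwise the lower endpoint satisfies $\ell_x-\ell_x^F\ge1$, an event of probability at most $C\Gamma$. Let $t(e)=p\sum(\Delta_yg)^2$, summed over the edges of kind (iii) with lower endpoint $e$. Let $t_F(e)$ be the same sum restricted to $y\in F$. Pairwise independence, $t\le5$ and $p\le\delta$ give
$$\mathbb E_Ft_F^2\le\delta^2t^2+\delta pt\le6\delta^2t.$$
Since $\mathbb Et=\mathcal M$, Cauchy–Schwarz yields
$$\delta\mathcal M\le C\Gamma e^{-L/2}+C\delta\sqrt{\Gamma\mathcal M}.$$
As $e^{-L/2}\le\delta$, it follows that $\mathcal M\le C\Gamma$.

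Substituting the three bounds in (A.4), we find
$$\Pr[\text{dark}]\Pr[\text{bright}]\le\operatorname{Var}f\le L^C2^{-cJ}.$$
On the other hand,
$$c\le\mathbb E\ell_x\le1/L+L\Pr[\text{intermediate}]+L\Pr[\text{bright}].$$
If the bound in (A.2) exceeds $L^{-2}$, then (IV.1) is trivial after increasing $C$. Otherwise $\Pr[\text{bright}]\ge c/L$, and (IV.1) follows.

**Step 4: return to time $\tau$.** For each $y$, add independent noise of duration $\tau'-\tau$ on $\Omega\setminus y$. List $y$ if the time-$\tau'$ statistic $\ell_y$ is then below $2J-L(\tau')$.

By (IV.1), an error is missed with probability at most $2L^C2^{-cJ}$. Since $\mathbb Ee^{-\ell_y}=1$, a non-error is listed with probability at most $Cpe^{2J}$. Lemma 2.1(d) now gives the bound on $\sigma_{3J}$. ∎

## Appendix B: Proofs of Theorem 4.2 and Corollary 4.3

*Proof of Theorem 4.2.* Let $X=-\ln\Pr[e\mid S]$. Then
$$X=L|e|+\ln P(S)+\text{constant}.$$
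Writing $P(s)=(1-p)P_y(s)+pP_y(s+v_y)$ gives

$$\Delta_yX=L-\ell_y(S(e\setminus y))=\ln\frac{1+\rho_ye^L}{1+\rho_ye^{-L}}\in[0,2L]. \tag{B.1}$$

For $0\le z\le e^A$ we have $\ln^2(1+z)\le CA^2z/(1+z)$. Efron–Stein therefore gives

$$\operatorname{Var}X\le CA^2w+4L^2\sigma_A. \tag{B.2}$$

Put $\delta=2^{-J}$ and $V=\sum_y(1_F(y)-\delta)(e_y-\mu_y)$. Given $F$, the variable $V$ is orthogonal to every function of $S$, and in particular to $\ln P^F(S^F)$. Pairwise independence now gives
$$\mathbb E[X^FV]=L\,\mathbb E\big[|e\setminus F|\,V\big]=-L\delta(1-\delta)w,\qquad \mathbb EV^2=\delta(1-\delta)w.$$
By Cauchy–Schwarz,
$$L^2\delta(1-\delta)w\le\mathbb E\operatorname{Var}(X^F\mid F).$$
Apply (B.2) to the augmented system. ∎

*Proof of Corollary 4.3.* Let $J=\lceil\ln^3m\rceil$. Start with a flat of codimension $k_0$, and augment successively by $J$ independent $\lfloor\log_2m\rfloor$-probes.

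Except with probability $2^{-m/2}$, all the defining forms are jointly independent. The union then has size $o(N)$. By (II.1), its rank is at most $CK(2^{-ck_0}+Jm^{-c})=o(K)$. Theorem 4.1 therefore shows that the expected value of $\sigma_{3J}$ at every stage is at most $pN2^{-cJ}$.

Let $w_i$ be the expected value of $w$ after $i$ probes. Since $L=\Theta(m)$, Theorem 4.2 gives
$$w_i\le Cm(3J/L)^2w_{i+1}+Cm\,pN2^{-cJ}\le\tfrac12w_{i+1}+Cm\,pN2^{-cJ}.$$
As $w_J\le pN$, we obtain $w_0\le K2^{-c'J}$. The claim follows from (II.2). ∎

## Appendix C: Proof of Lemma 5.1

(a) Fix $x$. For each hyperplane $F\ni x$, the degree-$a$ syndrome determines the degree-$(a-1)$ syndrome on $F$, because $1_F$ has degree one. Let $\rho_F$ be the ratio $\rho_x$ in this smaller cube, viewed as a function of the full syndrome. It is positive, since the atoms of the smaller cube sum to zero. Adding $v_x$ replaces it by its reciprocal.

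There are $2^n-1$ such hyperplanes, and each $y\ne x$ lies in $\nu=2^{n-1}-1$ of them. Let $g=\prod_F\rho_F^{1/(2\nu)}$ and $S_0=S_a(e\setminus x)$. Cauchy–Schwarz and Finner's inequality give
$$Z(n,a)\le\big(\mathbb Eg(S_0)\;\mathbb E[1/g(S_0+v_x)]\big)^{1/2}=\mathbb Eg(S_0)\le Z(n-1,a-1)^{(2^n-1)/\nu}.$$
The last exponent is at least two.

(b) Let $s=\lceil3\log_2m\rceil$. If $C$ is large, (II.1) gives $h_2(q)\le R(n-s,a-s)/2$. By Lemma A.1, the cube $(n-s,a-s)$ satisfies $\mathbb E\varphi(\ell_x)=\mathbb E\ell_x\ge c$.

Since $|\ell_x|\le Cm$, we have $\varphi(\ell_x)\le Cm(1-e^{-\ell_x/2})^2$. Also
$$\mathbb E(1-e^{-\ell_x/2})^2=2-2\,\mathbb Ee^{-\ell_x/2}.$$
Hence $Z(n-s,a-s)\le1-c/m$. Part (a) gives $Z(n,a)\le(1-c/m)^{m^3}=\mathsf{negl}$. ∎

## Appendix D: Proof of Theorem 5.2

Fix the confinement bound $h=K2^{-C_2k}$. Say that a cube has *guarantee* $(\alpha,\alpha')$ if, for every interference as in the theorem, some list satisfies
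$$\mathbb E|e\setminus\Lambda|\le\alpha\mathcal I+\mathsf{negl},\qquad\mathbb E|\Lambda\setminus e|\le\alpha'\mathcal I+\mathsf{negl}.$$

For an integer $j$, put
$$b=\lfloor\gamma j\rfloor,\qquad \lambda=2^j\gamma^b(1-\gamma)^{j-b},\qquad \theta=2^{j+1}\Big/\binom jb.$$
By Stirling's formula, $\lambda$ grows exponentially in $j$, while $\theta/\lambda=O(\sqrt j)$. Fix a constant $j$ for which $\lambda>1$ and $\theta\le\lambda^{1+\beta}/4$. Let $d=\lceil C_1k\rceil$.

**Step 1: reduction to a smaller cube.** Suppose that Lemma 5.1(b) applies to $(n-j,a-j)$. We show that a guarantee $(\alpha,\alpha')$ for $(n-j,a-b)$ implies the guarantee $(\theta\alpha,\theta\alpha')$ for $(n,a)$.

Partition $\mathbb F_2^n$ into cells according to the first $j$ coordinates. Fix $z\in\mathbb F_2^j$, and let $B$ be the union of the cells $z+1_T$ with $|T|=b$. Put
$$W'=(W,\,e\setminus B),\qquad O'=(O,\,Y\bmod G_B).$$
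This pair is independent of $e\cap B$.

The indicator of a cell outside $B$ has degree $j$ and vanishes on $B$. Thus $(W,O')$ determines the degree-$(a-j)$ syndrome of every such cell. By Lemma 5.1(b), it determines $e\setminus B$ except with negligible probability. It follows that $W'$ is $h$-confined by $O'$, and that $H(e\setminus B\mid W,O')=\mathsf{negl}$.

The polynomial $\prod_{i\in T}(x_i+z_i)$ equals one on the cell $z+1_T$ and zero on the other cells of $B$. Multiply it by the polynomials of degree at most $a-b$ in the last $n-j$ variables. This extracts from $Y$ an observation
$$Y_T=S_{a-b}(e_T)+\xi_T(W',O'),$$
where $e_T$ is the error set of that cell.

Order the sets $T$, and let $O_T$ consist of $O'$ and all earlier observations $Y_{T'}$. Then $(W',O_T)$ is independent of $e_T$. By the chain rule,
$$\sum_TI(W';Y_T\mid O_T)\le I(W;Y\mid O')+\mathsf{negl}\le\mathcal I+\mathsf{negl}.$$
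The second inequality holds because $O'$ consists of $O$ and a function of $Y$.

Applying the assumed guarantee in each cell gives a list on $B$. In expectation it has at most $\alpha\mathcal I+\mathsf{negl}$ misses and $\alpha'\mathcal I+\mathsf{negl}$ false entries. Repeat this for all $2^j$ values of $z$. Each point is covered $\binom jb$ times, so a majority vote multiplies both bounds by at most $\theta$.

By (II.1) and (V.1), we may apply this reduction $d$ times to a $k$-light cube. Negligible terms grow only by a factor $2^{O(k)}$. From now on, $(n,a)$ denotes the resulting cube, so that $R(n,a)\ge\lambda^d2^{\beta k-o(k)}p$.

**Step 2: a randomized decoder.** Put
$$s=\lfloor\tfrac d2\log_2\lambda\rfloor,\qquad M=\lfloor\lambda^d(1-\gamma)^s\rfloor\ge2^s,\qquad T_0=M2^s\tau.$$
Choose a uniform surjective linear map $\pi:\mathbb F_2^n\to\mathbb F_2^{n-s}$ and a uniform time $T\in[T_0,2T_0]$. Retain only the checks $g\circ\pi$. The image of $e$ modulo two is noise of duration $2^s\tau$ in the cube $(n-s,a)$. Add independent noise to bring its duration to $T$.

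Call the total error set $E$, its density $q$, and its log-odds $L_T=\ln\frac{1-q}q$. By (II.1),
$$q\le2T_0\le2^{-\beta k/2}R(n-s,a),$$
so Lemma 5.1(b) applies.

Let $Q'$ be the law of the resulting observation given $(O,\pi,T)$, and let $Q$ be its law given also $W$. Let $\ell_z$ and $\ell^W_z$ be the log-likelihood increments of $Q'$ and $Q$, respectively. *Flag* $z$ if $\ell_z\le2-L_T$ at the observation.

Let $\ell_z^0$ be the value of $\ell_z$ when $E$ is replaced by $E\setminus z$. Define
$$\mathrm{miss}_z=\{\ell^0_z<L_T-2\},\qquad \mathrm{false}_z=\{\ell^0_z\le2-L_T\}.$$
A point $z\in E$ is unflagged exactly on $\mathrm{miss}_z$. A point $z\notin E$ is flagged exactly on $\mathrm{false}_z$.

Let $\kappa=D(\mathrm{law}(Y\mid W,O)\,\|\,\mathrm{law}(Y\mid O))$, a function of $(W,O)$. Then $\mathbb E\kappa=\mathcal I$ and $\kappa\le-\ln\Pr[W\mid O]$. By confinement, $\kappa\le h+m^2$ except with negligible probability. Data processing and Lemma 2.1(b), integrated over $T$, give
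$$\sum_z\mathbb E\big[\varphi(\ell_z^W-\ell_z)\mid W,O\big]\le\kappa/T_0.$$

By Lemma 5.1(b) and (B.1), the value of $\ell^W_z$ at $E\setminus z$ is at least $L_T-1$, except with negligible probability. On $\mathrm{miss}_z$, the case $z\notin E$ then contributes at least $\varphi(1)$ to the integrand. On $\mathrm{false}_z$, the case $z\in E$ has probability $q$ and contributes at least $\varphi(3-2L_T)\ge c/q^2$. Therefore

$$\sum_z\Pr[\mathrm{miss}_z\mid W,O]\le\frac{C\kappa}{T_0}+\mathsf{negl},\qquad \sum_z\Pr[\mathrm{false}_z]\le C\mathcal I+\mathsf{negl}. \tag{D.1}$$

**Step 3: voting.** Let $\Lambda$ consist of those $x$ for which $\pi x$ is flagged with probability at least $1/2$, over the randomness of Step 2.

Except with negligible probability, $|e|\le2p2^n$. In that case
$$\Pr[E_{\pi x}\ne e_x\mid e]\le|e|2^{s-n}+2T_0\le1/4.$$
A false entry $x$ thus has $\Pr[\mathrm{false}_{\pi x}\mid e,W,O]\ge1/4$. Each fibre of $\pi$ has $2^s$ points, so (D.1) gives
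$$\mathbb E|\Lambda\setminus e|\le C2^s\mathcal I+\mathsf{negl}.$$

Similarly, a missed error $x$ has $g(x)\ge1/4$, where $g(x)=\Pr[\mathrm{miss}_{\pi x}\mid e,W,O]$. This function does not depend on $e_x$, so

$$\mathbb E|e\setminus\Lambda|\le16p\sum_x\mathbb Eg(x)^2+\mathsf{negl}. \tag{D.2}$$

Condition on $(W,O)$. Let $\bar g=\mathbb E_eg$, and let $\eta$ be the average of $\bar g$ over $x$. By (D.1),
$$\eta\le\frac{C\kappa}{Mp2^n}+\mathsf{negl}.$$
Since $p2^n\ge K2^{-O(k)}$, a large enough $C_2$ ensures that $\eta\le2^{-2s}$ except with negligible probability.

For fixed $(\pi,T)$, the set $E$ is the sum of $M$ independent copies of $\pi e$ and an independent remainder. The centered conditional expectations of an indicator, given the individual copies, are orthogonal and have equal norms. Hence $\operatorname{Var}_eg(x)\le\bar g(x)/M$.

It remains to bound $\bar g$. Write $\bar g=\mathbb E_\pi g_\pi$, where $g_\pi(x)=\Pr[\mathrm{miss}_{\pi x}\mid W,O,\pi]$ is constant on the fibres of $\pi$. Let $\Pi_\pi$ average over these fibres, and use normalized $L^2$ norms. A nonconstant character survives $\Pi_\pi$ with probability at most $2^{-s}$. Since $0\le g_\pi\le1$, it follows that
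$$\|\bar g\|^4=\big(\mathbb E_\pi\langle\Pi_\pi\bar g,g_\pi\rangle\big)^2\le(\eta^2+2^{-s}\|\bar g\|^2)\,\eta.$$
Thus $\|\bar g\|^2\le\eta^{3/2}+2^{-s}\eta$. Substituting in (D.2) gives
$$\mathbb E|e\setminus\Lambda|\le\frac{C\mathcal I}{M2^s}+\mathsf{negl}\le C\lambda^{-d(1+\beta)}\mathcal I+\mathsf{negl}.$$

By Step 1, the original cube has guarantee $(C\theta^d\lambda^{-d(1+\beta)},\,C\theta^d2^s)$. The first entry is at most $C4^{-d}\le2^{-C_1k}$. The second is at most $2^{C_2k}$ once $C_2$ is large enough. ∎

## Appendix E: Proofs of Theorems 5.3 and 5.4

*Proof of Theorem 5.3.* Observing a syndrome modulo $U$ is equivalent to observing its sum with a uniform $W\in U$. Apply Theorem 5.2 with $C_1+1$ in place of $C_1$, and let $C_2$ be the resulting constant. Put $A=(C_1+C_2+1)k$. By Lemma 2.1(d), every $k$-light cube modulo a subspace of dimension at most $u$ satisfies
$$w\le2^{C_2k+1}u+\mathsf{negl},\qquad \sigma_A\le2\cdot2^{-(C_1+1)k}u+\mathsf{negl}.$$

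Let $w_i$ be the largest value of $w$ for the cube $(m-k-2-i,\,r-1-i)$ modulo such a subspace. Augmenting one of these systems by a hyperplane gives a system of the same kind with index $i+1$. Indeed, the polynomials vanishing on a hyperplane are the multiples of its defining affine form.

Apply Theorem 4.2 with $J=1$. The probe is empty with probability $2^{-\Omega(m)}$, and this case is absorbed in the left side because $\sigma_A\le2w$. A probe equal to the whole cube contributes zero. Since $(A/L)^2=O(m^{-2/3})$, we obtain
$$w_i\le m^{-1/2}w_{i+1}+C2^{-(C_1+1)k}u+\mathsf{negl}.$$

Iterate $\lceil2(C_1+C_2+2)k/\log_2m\rceil$ times. All the cubes involved are $k$-light, so
$$w_0\le C2^{-(C_1+1)k}u+\mathsf{negl}.$$
The claim follows from (II.2), because $Cm^2\le2^k$. ∎

*Proof of Theorem 5.4.* Let $B$ and $F$ be distinct parallel flats of equal dimension. Then $B\cup F$ is a flat whose dimension is larger by one. Put
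$$W=e\setminus(B\cup F),\qquad O=S\bmod G_{B\cup F}.$$
This pair is independent of $e\cap F$.

Choose an affine form that equals zero on $B$ and one on $F$. Multiply it by extensions of the polynomials of degree at most $r-1$ on $F$. This shows that $S\bmod G_B$ determines both $O$ and an observation

$$Y=S_{r-1}(e\cap F)+\xi(W), \tag{E.1}$$

where $\xi$ is linear.

We use this when $B\cup F$ has codimension $k$ or $k+1$. Let $X=-\ln\Pr[W\mid O]$. By (IV.2), $\mathbb EX\le2\Psi_k$. By (B.1) and Freedman's inequality, $X\le h$ except with negligible probability, where
$$h=2\Psi_k+K^{2/3}\le3K2^{-C_*k}.$$
At most $e^h$ values have conditional probability at least $e^{-h}$. Hence $W$ is $h$-confined by $O$.

**Stage 1: partial support.** Let $B$ have codimension $k+1$. For each parallel flat $F\ne B$, apply Theorem 5.2 with $C_1=6$ to (E.1). This is allowed when $C_*$ is large, and here $\mathcal I\le\Psi_k$. The union of the resulting lists is a list $\Lambda$, computed from $S\bmod G_B$, with

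$$\mathbb E|(e\setminus B)\setminus\Lambda|\le2^{-4k}\Psi_k+\mathsf{negl},\qquad \mathbb E|\Lambda\setminus e|\le2^{C_3k}\Psi_k+\mathsf{negl}. \tag{E.2}$$

The constant $C_3$ does not depend on $C_*$.

**Stage 2: completion.** Now let $B$ have codimension $k+2$, and fix a parallel flat $F\ne B$. Stage 1, applied to $B\cup F$, gives a list $\Lambda=\Lambda(O)$ for $W$. Let $E=W\setminus\Lambda$ be the set of missed errors. By (II.2) and (E.2),
$$H(E)\le Cm^22^{-4k}\Psi_k+\mathsf{negl}.$$

Let $u$ be the dimension of the space of linear relations among the atoms of $\Lambda\cup E$ modulo $G_{B\cup F}$. Given $(O,E)$, the set $W$ lies in a known affine space of dimension $u$. Therefore $\xi(W)$ lies in a known coset of a subspace $U$ with $\dim U\le u$.

To bound $u$, suppose that the atoms of $W$ satisfy $u'$ independent relations modulo $G_{B\cup F}$. Then $2^{u'}$ subsets of $W$ produce the same value of $O$, and each is at least as likely as $W$. Hence $u'\ln2\le X$. Since $u\le u'+|\Lambda\setminus W|$, (E.2) gives
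$$\mathbb Eu\le2^{(C_3+1)k}\Psi_k+\mathsf{negl}.$$

Apply Theorem 5.3 with $C_1=C_3+5$, and let $u_0=K2^{-C_4k}$ be its dimension bound. Choose $C_*$ so large that $h/u_0\le2^{-(C_3+5)k}$. Condition on $(O,E)$, which is independent of $e\cap F$.

If $u\le u_0$, then $Y$ determines $S_{r-1}(e\cap F)$ modulo $U$. The remaining entropy of $e\cap F$ is at most $2^{-(C_3+5)k}u+\mathsf{negl}$.

If $u>u_0$, we bound the remaining entropy by that of $W$, up to a negligible term. This is valid because $(W,Y)$ determines $e\cap F$ except with negligible probability, by Lemma 5.1(b). By confinement, the total contribution of this case is at most
$$h\Pr[u>u_0]+\mathsf{negl}\le(h/u_0)\,\mathbb Eu+\mathsf{negl}.$$

Combining the two cases gives
$$H(e\cap F\mid S\bmod G_B)\le H(E)+H(e\cap F\mid Y,O,E)\le Cm^22^{-4k}\Psi_k+\mathsf{negl}.$$
Summing over the $2^{k+2}-1$ flats $F$ yields $\Psi_{k+2}\le2^{-k}\Psi_k+\mathsf{negl}$. ∎
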